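\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{example}[theorem]{Example}

\def\cC{\mathcal{C}}
\def\cF{\mathcal{F}}
\def\cH{\mathcal{H}}
\def\cM{\mathcal{M}}
\def\cP{\mathcal{P}}
\def\cS{\mathcal{S}}
\def\eps{\varepsilon}
\def\La{\Lambda}
\def\st{\Rightarrow}

\title{Biembeddings of Steiner triple systems of large order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The work of Ringel and Youngs on the Map Color Theorem produced triangular embeddings of complete graphs whose faces can be properly $2$-colored. Each color class of such an embedding is a Steiner triple system, and the embedding is a \emph{biembedding} of the two systems. It has been an open problem whether every Steiner triple system occurs in a biembedding. We solve this problem for all sufficiently large orders $n$. Every Steiner triple system of such an order has a nonorientable biembedding, and it has an orientable one if and only if $n\equiv 3$ or $7 \pmod{12}$. In each case the second system can be chosen in $n^{(1/6-o(1))n^2}$ ways. For these orders it follows that $K_n$ has $n^{(1/3-o(1))n^2}$ nonisomorphic triangular embeddings, where the constant $1/3$ is best possible. The orientable result extends to decompositions of $K_n$ into an odd number of short circuits, provided that no two vertices lie together on many of them. The proof applies the three-vertex identification of Ellingham and Ellis-Monaghan to the links of vertices.
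\end{abstract}

\section{Introduction}\label{sec:intro}

Suppose that the edges of a graph are partitioned into circuits, and that we want all of these circuits to bound faces of an embedding. The remaining faces then form a second partition into circuits, which we are free to choose. Making the new circuits long gives a surface of large genus, and making them short gives a surface of small genus. For a simple graph the smallest conceivable genus occurs when every new circuit is a triangle.

Here we study the case in which the graph is complete and the given circuits are themselves triangles. A decomposition of $K_n$ into triangles is a \emph{Steiner triple system} of order $n$, and one exists exactly when $n\equiv 1$ or $3\pmod 6$. If the triangles of two such systems $\cS$ and $\cS'$ are together the faces of an embedding of $K_n$, then the embedding is a \emph{biembedding}, and we call $\cS'$ a \emph{mate} of $\cS$. A basic open question about biembeddings is whether every Steiner triple system of order at least $9$ has a mate, and whether it has an orientable one whenever Euler's formula permits. The survey of Grannell and Griggs \cite{GG07} describes the subject and its open problems.

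Our main result answers both parts of this question affirmatively for all sufficiently large $n$. Every system of large order $n$ has a nonorientable mate (Theorem \ref{thm:nonori}), and it has an orientable mate if $n\equiv 3$ or $7\pmod{12}$ (Corollary \ref{cor:ori}). We make no assumption on the structure of the system. We also find the number of mates, up to a factor $1+o(1)$ in the exponent. The proof gives no explicit lower bound on $n$, so the question remains open for a finite set of orders.

There are two lines of earlier work on the question. The first constructs particular biembeddings, using current graphs, recursion, or the algebraic structure of a system such as the Bose system \cite{GGS98}. It determines which orders occur.

\begin{theorem}[Ringel \cite{Rin74}; Youngs \cite{You70}; Grannell and Korzhik \cite{GKo04}]
There is an orientable biembedding of some pair of systems of order $n$ for every $n\equiv 3,7\pmod{12}$, and a nonorientable one for every $n\equiv 1,3\pmod 6$ with $n\ge 9$.
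\end{theorem}

The second line treats all systems of a fixed small order by computer.

\begin{theorem}[Bennett, Grannell, and Griggs \cite{BGG04}; Grannell, Griggs, and Knor \cite{GGK09}]
Each of the $80$ Steiner triple systems of order $15$ has both a nonorientable and an orientable biembedding.
\end{theorem}

We know of no earlier result that covers all systems in an infinite set of orders. A related problem is to count the triangular embeddings of $K_n$. There are at most $n^{(1/3+o(1))n^2}$ of them. Bonnington, Grannell, Griggs, and \v{S}ir\'a\v{n} \cite{BGGS00} constructed $2^{cn^2}$ in certain residue classes. Grannell and Griggs \cite{GG08}, and later Grannell and Knor \cite{GKn12}, obtained $n^{cn^2}$ for certain infinite sets of orders, with small constants $c>0$. Our count of mates gives the correct constant $1/3$ for every large order that admits a biembedding (Corollary \ref{cor:count}).

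At the opposite extreme of large genus, arbitrary prescribed faces have proved more tractable. Grannell, Griggs, and \v{S}ir\'a\v{n} \cite{GGS05} completed every Steiner triple system to an orientable embedding with a single extra face. Our starting point is the following result of the same kind.

\begin{theorem}[Ellingham and Ellis-Monaghan \cite{EE25}]\label{thm:EE}
If every vertex of an eulerian digraph has total degree $2$ mod $4$, then any directed euler circuit can be completed to an orientable embedding by a second directed euler circuit.
\end{theorem}

Their proof repeatedly identifies three vertices lying on one face. With the right rotation at the new vertex, the face is cut into three segments and reassembled as a single face, and the other faces are undisturbed. Identifying two vertices instead changes the number of faces by one, so vertices of degree $0$ mod $4$ are the source of all parity difficulties.

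We use this idea with vertices and faces interchanged. Two Steiner triple systems on the same points always define a pseudosurface, in which the link of a vertex may consist of several cycles. Exchanging one small set of triangles for another cuts and reassembles the links at all the vertices involved. We choose an exchange that acts as a three-way splice at all of these vertices but two, and arrange that those splices do no damage. What remains is a device that merges two link cycles at each of two chosen vertices. We place many such devices before choosing the rest of the mate, and use them at the end to make every link a single cycle.

The other ingredients are borrowed from design theory and extremal combinatorics. Setting aside a flexible structure in advance is the absorbing method of R\"odl, Ruci\'nski, and Szemer\'edi \cite{RRS06}. Covering most edges at random and then finishing inside a reserved graph follows Keevash \cite{Kee18}. We pass from a fractional packing to a sparse random hypergraph as Alon et al.\ do in \cite{AFHRRS}. Exchanges of triangles were used to produce new triangular embeddings from old ones in \cite{BGGS00}. We rely on a decomposition theorem of Keevash and Staden \cite{KS22} and a matching theorem of Ehard, Glock, and Joos \cite{EGJ20}, both stated in Section \ref{sec:term}.

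We first record the obstructions to completing a circuit decomposition with triangles (Section \ref{sec:nec}), and then prove the orientable result (Section \ref{sec:suff}). The nonorientable result follows by altering the given system on nine edges (Section \ref{sec:nonori}). We finish with the enumeration (Section \ref{sec:count}). The Appendix adapts the theorem of Keevash and Staden to graphs that are not regular.

\section{Terminology}\label{sec:term}

\subsection{Circuit decompositions and completions}

All graphs are simple and all embeddings are cellular; see \cite{MT01} for background. A \emph{circuit} is a closed trail, and a \emph{circuit decomposition} is a set of circuits that uses each edge exactly once. A \emph{transition} of a circuit at $v$ is a pair of edges that it uses consecutively at $v$.

We use the standard description of an embedding by its faces. Two circuit decompositions of a connected graph together form the faces of an embedding if and only if, at each vertex, their transitions join all the incident edges into one cycle. The embedding is orientable if and only if the edges can be directed so that every circuit of both decompositions becomes a directed circuit.

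\begin{definition}
A \emph{completion} of a circuit decomposition $\cC$ of $K_n$ is a Steiner triple system whose triangles, together with the circuits of $\cC$, are the faces of an embedding. It is \emph{orientable} or \emph{nonorientable} according to that embedding.

We say that $\cC$ is \emph{$\ell$-bounded} if each circuit has length at most $\ell$ and any two vertices lie together on at most $\ell$ circuits.
\end{definition}

Thus a Steiner triple system is $3$-bounded, and its completions are its mates.

\subsection{Links}

Directing each circuit of $\cC$ turns $K_n$ into a regular tournament $T$. We write $e^+$ and $e^-$ for the arcs that follow and precede an arc $e$ on its circuit. In an oriented graph, \emph{triangle} always means directed triangle. A \emph{packing} is a set of arc-disjoint triangles, and a \emph{triangle decomposition} is a packing that covers every arc.

\begin{definition}
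Let $\cP$ be a packing in $T$. The \emph{link} $\La_v(\cP)$ is a digraph with one \emph{node} for each arc of $T$ incident with $v$. We call its arcs \emph{steps}. There is a step $e\st e^+$ for each arc $e$ entering $v$. There is a step $f\st e$ whenever a triangle of $\cP$ contains an arc $f$ leaving $v$ and an arc $e$ entering $v$.
\end{definition}

Each link is a disjoint union of directed paths and directed cycles. A maximal path starts at an uncovered arc entering $v$ and ends at an uncovered arc leaving $v$. If $\cP$ is a triangle decomposition then the links consist of cycles. If moreover each link is a single cycle, then $\cP$ is an orientable completion of $\cC$.

\subsection{Typical oriented graphs}

The \emph{imbalance} of an oriented graph is the maximum of $|d^+(v)-d^-(v)|$ over its vertices, and the graph is \emph{balanced} if this is zero. An $n$-vertex oriented graph is \emph{$(d,\eps,t)$-typical} if the following holds for all disjoint vertex sets $X$ and $Y$ with $1\le s=|X|+|Y|\le t$. The number of vertices that receive an arc from every vertex of $X$ and send an arc to every vertex of $Y$ is $(1\pm\eps)d^sn$. Deleting at most $\gamma n$ arcs at each vertex changes each of these numbers by at most $t\gamma n$.

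The next theorem is the case of the directed theorem in \cite{KS22} in which every prescribed factor consists of triangles.

\begin{theorem}[Keevash and Staden \cite{KS22}]\label{thm:KS}
For every $d>0$ there are $t$, $\eps>0$, and $n_0$ with the following property. Let $D$ be a $(d,\eps,t)$-typical oriented graph on $n\ge n_0$ vertices, where $3\mid n$, and suppose that all indegrees and outdegrees are equal. Then $D$ has a triangle decomposition.
\end{theorem}

We need the following variant, which is derived in the Appendix.

\begin{proposition}\label{prop:dec}
For every $d>0$ there are $t$, $\eps>0$, $K$, and $n_0$ such that the following hold for each $(d,\eps,t)$-typical oriented graph $D$ on $n\ge n_0$ vertices.
\begin{enumerate}[(a),nosep]
\item If $D$ is balanced and its number of arcs is divisible by $3$, then $D$ has a triangle decomposition.
\item If $D$ has imbalance at most $n^{2/3}$, then some packing leaves at most $Kn^{2/3}$ uncovered arcs at each vertex.
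\end{enumerate}
\end{proposition}

We also use a special case of \cite[Theorem 1.2]{EGJ20}.

\begin{theorem}[Ehard, Glock, and Joos \cite{EGJ20}]\label{thm:EGJ}
There are $\alpha>0$ and $\Delta_0$ such that the following holds for $\Delta\ge\Delta_0$. Let $H$ be a $3$-uniform hypergraph with maximum degree at most $\Delta$, maximum codegree at most $\Delta^{1/2}$, and at most $\exp(\Delta^{\alpha^2})$ edges. Let $\cF$ be a family of at most $\exp(\Delta^{\alpha^2})$ sets of edges, each of size at least $\Delta^{3/2}$. Then $H$ has a matching that contains $(1\pm\Delta^{-\alpha})|F|/\Delta$ edges of each $F\in\cF$.
\end{theorem}

We use Chernoff's bounds, for sums of independent indicators and for hypergeometric variables, and the bounded differences inequality; see \cite{JLR00}. An event is \emph{very likely} if its failure probability is smaller than any fixed negative power of $n$ for large $n$. The intersection of polynomially many such events is again very likely.

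\section{Necessary conditions for completions}\label{sec:nec}

Throughout this section $n\equiv 1$ or $3\pmod 6$, since otherwise there are no completions. The first obstruction is one of parity. We state it for arbitrary triangle decompositions, because we shall need it in that form.

\begin{observation}\label{obs:parity}
Let $\cP$ be a triangle decomposition of $T$, and let $c$ be the total number of cycles in the links $\La_v(\cP)$. Split each vertex into one vertex for each cycle of its link. Then $\cC$ and $\cP$ are the faces of an embedding in a disjoint union of closed orientable surfaces. The Euler characteristic $c-\binom n2+|\cC|+\frac13\binom n2$ is therefore even. Since $\frac23\binom n2$ is even, we have $c\equiv|\cC|\pmod 2$.
\end{observation}

An orientable completion has $c=n$, which is odd. This gives the following.

\begin{proposition}\label{prop:nec}
If $\cC$ has an orientable completion then $|\cC|$ is odd. In particular, a Steiner triple system of order $n$ can have an orientable mate only if $n\equiv 3$ or $7\pmod{12}$.
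\end{proposition}

There is also a local obstruction, which shows that it is not enough for the circuits to be short.

\begin{example}
Let $n\equiv 3\pmod 6$ with $n\ge 9$. Fix vertices $u$ and $v$, and take a Steiner triple system on the other $n-2$ vertices. Add one triangle $uvz$, split the remaining $n-3$ vertices into pairs $\{x,y\}$, and add the $4$-cycle $uxvy$ for each pair. At every vertex $x\ne u,v$, this decomposition has the transition $\{xu,xv\}$. A completion would contain some triangle $uvx$, which repeats that transition and creates a cycle of length $2$ at $x$. So there is no completion of either kind.
\end{example}

\section{Sufficient conditions for orientable completions}\label{sec:suff}

We now show that parity is the only obstruction for $\ell$-bounded decompositions of large complete graphs. We set aside a sparse random set $R$ of arcs, and place a small packing that can later repair any link cycle passing through $R$. We then cover almost all other arcs without closing any link cycle, and finish the decomposition using $R$.

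\subsection{Splices and couplers}

The following lemma is the form in which we use the vertex identifications of \cite{EE25}. Part (a) is their three-vertex identification on a single face, with a link in the role of the face. Part (b) corresponds to their treatment of an even number of vertices.

\begin{lemma}[Splicing]\label{lem:splice}
Suppose that a link contains steps $f_i\st e_i$ for $1\le i\le k$, and that we replace them by the steps $f_i\st e_{i+1}$, with subscripts modulo $k$.
\begin{enumerate}[(a),nosep]
\item Suppose that $k=3$ and the three steps occur in order on a path from $f_1$ to $e_3$. Then this path is replaced by a path with the same ends and the same nodes.
\item Suppose that $k=6$ and the first five steps occur in order on a path $P$ from $f_1$ to $e_5$. Let $P'$ be the path $f_6\st e_6$. If $P$ and $P'$ lie on different cycles, then these two cycles are replaced by one.
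\end{enumerate}
\end{lemma}

\begin{proof}
Write $e_i\leadsto f_{i+1}$ for the unchanged segment of the path between these nodes. In (a) the new path is
\[
f_1\st e_2\leadsto f_3\st e_1\leadsto f_2\st e_3 .
\]
In (b) the paths $P$ and $P'$ are replaced by
\[
f_1\st e_2\leadsto f_3\st e_4\leadsto f_5\st e_6
\quad\text{and}\quad
f_6\st e_1\leadsto f_2\st e_3\leadsto f_4\st e_5 .
\]
These have the same nodes as $P\cup P'$, but their last nodes have been exchanged. This joins the two cycles.
\end{proof}

To perform splices we need an oriented graph with two triangle decompositions. Let $Q$ have vertices $p$, $q$, $r_0$, $r_1$, and $x_j,y_j$ for $j\in\mathbb Z_6$, where the subscript of $r$ is read modulo $2$. Its $54$ arcs are those of the \emph{black} triangles below, and they are also those of the \emph{white} triangles:
\[
\begin{array}{llll}
\text{black:} & (p,x_j,y_j), & (q,x_j,y_{j+1}), & (r_j,x_j,y_{j+2}),\\
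\text{white:} & (p,x_j,y_{j+1}), & (q,x_j,y_{j+2}), & (r_j,x_j,y_j),
\end{array}
\qquad j\in\mathbb Z_6 .
\]
The vertices $p$ and $q$ are the \emph{poles}. They are nonadjacent and have degree $12$, while all other vertices have degree $6$.

At each vertex the black and white triangles alternate around a single cycle of neighbors. At a pole this cycle passes through all the $x_j$ and $y_j$, and at $r_i$ it passes through those with $j\equiv i\pmod 2$. At $x_j$ it is $(p,y_j,r_j,y_{j+2},q,y_{j+1})$, and at $y_j$ it is $(p,x_j,r_j,x_{j-2},q,x_{j-1})$. So at each vertex we can label the arcs in such a way that the black triangles give steps $f_i\st e_i$ and the white triangles give steps $f_i\st e_{i+1}$, as in Lemma \ref{lem:splice}. We have $k=6$ at the poles and $k=3$ elsewhere.

\begin{definition}
A \emph{coupler} in a packing is a copy of $Q$ whose black triangles belong to the packing, together with a path in the link at each of its vertices. At a pole the path is as in Lemma \ref{lem:splice}(b), and elsewhere it is as in Lemma \ref{lem:splice}(a). The paths $P$ and $P'$ at a pole are its two \emph{handles}. To \emph{switch} the coupler is to replace its black triangles by its white ones.
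\end{definition}

Switching a coupler does not change the node sets of the link cycles, except at the poles. At a pole whose handles lie on different cycles, it merges those cycles.

\subsection{Choosing an orientation and a reserve}

\begin{lemma}\label{lem:random}
Fix $\ell$, $t$, $\eps>0$, and $0<\eta<1/\ell$, and let $n$ be sufficiently large. Let $\cC$ be an $\ell$-bounded circuit decomposition of $K_n$ in which at most two circuits have already been directed. Then we can direct the other circuits, and choose a spanning subgraph $R$ of the resulting tournament $T$, so that the following hold.
\begin{enumerate}[(a),nosep]
\item $T$ is $(1/2,\eps,t)$-typical.
\item For all distinct vertices $v,a,b$, at least $n/10$ transitions $x\to v\to y$ of $\cC$ satisfy $a\to x$ and $y\to b$.
\item $R$ is $(\eta/2,\eps,t)$-typical and has imbalance at most $n^{2/3}$.
\item No circuit contains two arcs of $R$, and each vertex lies on at most $\ell\eta n$ circuits that contain one.
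\end{enumerate}
\end{lemma}

\begin{proof}
Make the following choices independently for each circuit. Give it a uniformly random direction, unless it already has one. Put at most one of its arcs into $R$, each arc having probability $\eta$.

Every quantity to be estimated concerns a bounded set $W$ of vertices. It depends only on the $O(n)$ circuits that meet $W$, and each of these circuits can change it by $O(1)$. By the bounded differences inequality it is very likely to be within $n^{3/5}$ of its mean.

Only $O(1)$ circuits contain two vertices of $W$ or have a prescribed direction. If we ignore the vertices on these circuits, then edges incident with different vertices of $W$ lie on different circuits, and so behave independently. Hence the means in (a), (b), and (c) are $2^{-s}n$, $n/8$, and $(\eta/2)^sn$, with errors $O(1)$. The mean in (d) is at most $\ell\eta n/2$. The bound on the imbalance follows from the case $s=1$.
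\end{proof}

\subsection{Placing the couplers}

In this subsection the implicit constants depend only on $\ell$.

\begin{lemma}\label{lem:frame}
Let $\eta$ be sufficiently small in terms of $\ell$, and let $n\equiv1,3\pmod 6$ be sufficiently large. Let $\cC$, $T$, and $R$ be as in Lemma \ref{lem:random}, with $t\ge 6$ and $\eps\le 1/2$, and suppose that $|\cC|$ is odd. Then $T-R$ has a packing $\cP_0$, with $O(\eta^{1/2}n)$ triangles at each vertex, that has the following property.

Let $\cP\supseteq\cP_0$ be a triangle decomposition of $T$. Suppose that for each $v$, every cycle of $\La_v(\cP)$ either is a cycle of $\La_v(\cP_0)$ or has a node in $R$. Then $T$ has a triangle decomposition that contains $\cP\setminus\cP_0$ and in which every link is a single cycle.
\end{lemma}

\begin{proof}
We describe the packing, show that it can be placed in $T$, identify its link cycles, and then use it.

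\medskip\noindent\emph{Step 1: the design.}
List the arcs of $R$ at each vertex $v$ as $h_{v,1},\dots,h_{v,m(v)}$, where $2\le m(v)\le 2\eta n$. A \emph{task} is a pair $(v,i)$ with $1\le i<m(v)$. Number the tasks from $1$ to $N$, where $N\le 2\eta n^2$. Choose vertices $z_1,\dots,z_{2N}$ so that consecutive ones are distinct, and so that neither $z_{2j-1}$ nor $z_{2j}$ is the vertex of task $j$. If we always take a permitted vertex that has been used least often, then no vertex is used more than $5\eta n$ times.

We use the following copies of $Q$. For $1\le i<2N$, the copy $A_i$ has poles $z_i$ and $z_{i+1}$. For $1\le i\le 2N$, the copy $B_i$ has as its poles $z_i$ and the vertex of task $\lceil i/2\rceil$. Each vertex is a pole of $O(\eta n)$ copies. We call an arc \emph{primary} if it belongs to $R$ or to one of these copies. We shall ensure that no circuit of $\cC$ contains two primary arcs.

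To build paths in links we use wires. Let $e$ and $f$ be primary arcs that enter and leave $v$, respectively. Write $e^+=va$ and $f^-=bv$. A \emph{wire at $v$ from $e$ to $f$} consists of two triangles $(v,a,x)$ and $(v,y,b)$, where $x\to v\to y$ is a transition of $\cC$. It creates the path
\[
e\st va\st xv\st vy\st bv\st f
\]
in the link at $v$. Its \emph{roots} are $v$, $a$, and $b$, and its \emph{outer arcs} are $ax$ and $yb$. We require the following wires.
\begin{enumerate}[(i),nosep]
\item At each vertex of each copy of $Q$, wires from $e_i$ to $f_{i+1}$ form the path that makes the copy a coupler. There are four such wires at a pole and two elsewhere.
\item For each $i$, take one handle at $z_i$ from each of $A_{i-1}$, $A_i$, and $B_i$, omitting any of these that do not exist. Wires join these handles into a cycle, called \emph{bead $i$}.
\item Suppose that task $j$ is $(v,i)$. For each of $B_{2j-1}$ and $B_{2j}$, assign one handle at $v$ to $h_{v,i}$ and the other to $h_{v,i+1}$. For each arc $h_{v,i}$, wires join it and the handles assigned to it into a path, called \emph{strand $(v,i)$}. The node $h_{v,i}$ comes first on this path if it enters $v$, and last if it leaves $v$.
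\end{enumerate}
A primary arc starts at most one wire and ends at most one wire. The packing $\cP_0$ consists of all the black triangles and all the triangles of wires.

\medskip\noindent\emph{Step 2: placing the triangles.}
We proceed greedily. A circuit of $\cC$ is \emph{marked} once it contains an arc of $R$ or an arc that we have used. The \emph{load} of a vertex is the number of marked circuits through it, and a vertex is \emph{full} if its load is at least $\eta^{1/2}n$. Initially all loads are at most $\ell\eta n$. Only $O(\eta n^2)$ circuits are ever marked, so there are always $O(\eta^{1/2}n)$ full vertices. We shall see that all loads remain $O(\eta^{1/2}n)$.

For a vertex $u$, call a circuit through $u$ \emph{available at $u$} if it is unmarked and contains no full vertex other than $u$. Since $\cC$ is $\ell$-bounded, all but $O(\eta^{1/2}n)$ circuits through $u$ are available at $u$.

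First place the copies of $Q$. For each copy, start with its poles and add the other vertices one at a time. A new vertex must be joined in prescribed directions to at most six earlier vertices, so by Lemma \ref{lem:random}(a) there are at least $2^{-7}n$ candidates. We require each new arc to lie on a circuit that is available at its earlier end, and we require these circuits to be distinct. This excludes only $O(\eta^{1/2}n)$ candidates, so a choice exists. The load of a full vertex can increase only during the placement in which it became full, or during a placement in which it is a pole. Hence all loads are $O(\eta^{1/2}n)$ at the end of this stage. No circuit contains two primary arcs.

Next place the wires. Each root of a wire from $e$ to $f$ lies on the circuit containing $e$ or the circuit containing $f$. A circuit marked so far is associated in this way with at most two wires. So each vertex is a root of $O(\eta^{1/2}n)$ wires. For a given wire, Lemma \ref{lem:random}(b) supplies at least $n/10$ candidate transitions $x\to v\to y$. We require the circuits containing this transition, the arc $ax$, and the arc $yb$ to be distinct and to be available at $v$, $a$, and $b$, respectively. Again only $O(\eta^{1/2}n)$ candidates are excluded, and the loads remain $O(\eta^{1/2}n)$.

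The other two arcs of the wire, $e^+$ and $f^-$, lie on circuits that were already marked. Such a circuit has one primary arc and has length at least $3$. So these arcs are not in $R$, and are used by no other triangle of $\cP_0$. Thus $\cP_0$ is a packing in $T-R$, with $O(\eta^{1/2}n)$ triangles at each vertex.

\medskip\noindent\emph{Step 3: the beads are the only cycles in the links of $\cP_0$.}
Consider a step of $\La_u(\cP_0)$ that comes from a wire at a vertex other than $u$. One of its two nodes is an outer arc. No other arc on the circuit of an outer arc is covered by $\cP_0$, so this step lies on no cycle.

A cycle of $\La_u(\cP_0)$ can therefore use only black triangles and wires at $u$. If $e$ is a primary arc entering $u$, then $e^+$ is covered only when a wire starts at $e$. Also, a wire leads to a primary arc, which is covered only when it lies in a black triangle. So the cycle alternates between black steps and the wires listed in (i)--(iii). The only closed sequences of this kind are the beads.

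\medskip\noindent\emph{Step 4: switching.}
Let $\cP$ be as in the statement, and call a link cycle of $\cP$ a \emph{main cycle} if it is not a bead. Every main cycle at $v$ has a node in $R$, and so it contains a whole strand. Form a multigraph on the main cycles at $v$, in which the task $(v,i)$ joins the cycles containing strands $(v,i)$ and $(v,i+1)$. This multigraph is connected. Choose a spanning tree of it for each $v$, and let $J$ be the set of all tasks in these trees.

The total number of link cycles is $|J|+n+2N$. This number is odd by Observation \ref{obs:parity}, so $|J|$ is even. Let $j_1<j_2<\cdots$ be the elements of $J$, and select the couplers
\[
B_{2j_1-1},\quad B_{2j_2},\quad B_{2j_3-1},\quad B_{2j_4},\quad\dots .
\]
Deleting their subscripts from $1,2,\dots,2N$ leaves intervals of even length. Split these intervals into pairs $\{i,i+1\}$, and select $A_i$ for each pair. Now each task in $J$ has exactly one selected coupler, and each bead contains a handle of exactly one selected coupler. The other handle at that pole lies on a main cycle.

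At each vertex, then, the selected poles join the link cycles in the pattern of a tree. It consists of the chosen spanning tree on the main cycles, with the beads attached as leaves. Switch the selected couplers one at a time. The paths of different couplers are disjoint, so each coupler is still intact when its turn comes. By Lemma \ref{lem:splice}, each switch merges two cycles at each pole and preserves the node sets of the cycles elsewhere. At the end every link is a single cycle, and only triangles of $\cP_0$ have been replaced.
\end{proof}

\subsection{Covering most of the arcs}

Let $t_0$ and $2\eps_0$ be values of $t$ and $\eps$ supplied by Proposition \ref{prop:dec} for $d=1/2$. The random set in the next lemma will also allow us to count completions.

\begin{lemma}\label{lem:bulk}
Fix $0<\delta<1$ and let $n$ be sufficiently large. Let $\cP_0$ be a packing in $T$. Let $G$ be a spanning subgraph of $T$ that uses no arc of $\cP_0$, is $(1/2,\eps_0,t_0)$-typical, and has imbalance at most $n^{2/3}$.

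Then there is a random set $\cH$ of triangles of $G$, in which the triangles appear independently and each has probability at most $n^{\delta-1}$, with the following property. With probability at least $1/2$, the set $\cH$ contains a packing $\cP_1$ such that
\begin{enumerate}[(a),nosep]
\item at most $\delta n$ arcs of $G$ at each vertex are not covered by $\cP_1$, and
\item for each $v$, every cycle of $\La_v(\cP_0\cup\cP_1)$ is a cycle of $\La_v(\cP_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $L=\lceil 5/\delta\rceil$ and $k=\lceil n^{1/(10L)}\rceil$, and write $d(v)$ for the total degree of $v$ in $G$.

\medskip\noindent\emph{Step 1: weights on triangles.}
Let $U$ be a uniformly random set of $k$ vertices. By Chernoff's bound it is very likely that $G[U]$ is $(1/2,2\eps_0,t_0)$-typical, that it has imbalance at most $k^{2/3}$, and that each $v\in U$ has degree $(1+o(1))d(v)k/n$ in it. For each such $U$, fix a packing $\cP_U$ of $G[U]$ as in Proposition \ref{prop:dec}(b). For any other $U$, let $\cP_U$ be empty. For a triangle $\tau$ of $G$, define
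\[
w(\tau)=\frac{n(n-1)}{k(k-1)}\,\Pr(\tau\in\cP_U).
\]
The first factor is the reciprocal of the probability that two given vertices lie in $U$. It follows that
\[
w(\tau)\le \frac kn,\qquad
\sum_{\tau\ni e}w(\tau)\le 1\ \text{ for each arc $e$},\qquad
\sum_{\tau\ni v}w(\tau)=(1-o(1))\frac{d(v)}2\ \text{ for each vertex $v$}.
\]

\medskip\noindent\emph{Step 2: a nearly complete packing.}
Put each $\tau$ into $\cH$ independently with probability $kw(\tau)\le k^2/n\le n^{\delta-1}$. It is very likely that each arc lies in at most $\Delta=k+k^{2/3}$ triangles of $\cH$, and that each vertex $v$ lies in $(1+o(1))kd(v)/2$ of them.

Regard $\cH$ as a $3$-uniform hypergraph on the arcs of $G$. It has codegree at most $1$. Apply Theorem \ref{thm:EGJ}, with one set $F$ for each vertex $v$, consisting of the triangles of $\cH$ that contain $v$. We obtain a packing $\cP'\subseteq\cH$ that leaves $o(n)$ uncovered arcs at each vertex.

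\medskip\noindent\emph{Step 3: short rings.}
A \emph{ring at $v$ of length $j$} is a set of $j$ arc-disjoint triangles of $G$ through $v$ whose steps, together with paths of $\La_v(\cP_0)$, form one cycle. Call it \emph{short} if $j\le L$. We claim that it is very likely that, for every packing contained in $\cH$, each vertex $u$ lies in only $O(n^{1/2})$ triangles belonging to short rings of that packing.

First consider rings at $u$. A ring of length $j$ is determined by the cyclic sequence of its $j$ arcs entering $u$, so there are at most $n^j$ of them. The expected number of short rings at $u$ contained in $\cH$ is therefore at most $\sum_{j\le L}k^{2j}\le n^{1/2}$. Put $m=\lceil 10n^{1/2}\rceil$. The probability that $\cH$ contains $m$ such rings, no two sharing a triangle, is at most $n^{m/2}/m!\le(e/10)^m$. Distinct rings at $u$ in a packing share no triangle. So it is very likely that short rings at $u$ account for at most $Lm$ triangles.

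Now consider rings at a vertex $v\ne u$. Only one arc joins $u$ and $v$, so at most one triangle of such a ring contains $u$. Expose the triangles of $\cH$ that avoid $u$. It is very likely that each arc lies in at most $2k$ of them, and we condition on such an outcome.

Start at the node of $\La_v(\cP_0)$ corresponding to the arc between $u$ and $v$. Follow maximal paths of this link and steps of exposed triangles alternately, going forwards if that arc enters $v$ and backwards otherwise. After $j-1$ triangles and $j$ paths, at most one triangle containing $u$ can close the ring. Summing over $j\le L$ and over $v$, at most $nL(2k)^L$ triangles containing $u$ can complete a short ring. The expected number of these that lie in $\cH$ is at most $k^2L(2k)^L\le n^{1/2}$. It is very likely that at most $2n^{1/2}$ of them do, and this proves the claim.

\medskip\noindent\emph{Step 4: breaking the rings.}
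Fix an outcome for $\cH$ in which all of these very likely events hold. Delete from $\cP'$ every triangle in a short ring. Independently for each remaining ring, choose one of its triangles uniformly at random and delete it.

A triangle of a packing lies in at most three rings, one at each of its vertices, and a vertex lies in fewer than $n/2$ triangles. So the expected number of chosen triangles containing a given vertex is at most $3n/(2L)$. By Chernoff's bound there is a choice for which all these numbers are at most $2n/L$. The resulting packing $\cP_1$ has no rings, which gives (b). It leaves at most $4n/L+o(n)\le\delta n$ uncovered arcs at each vertex, which gives (a).
\end{proof}

\subsection{A sufficient condition and a lower bound}

We can now prove the main result for orientable surfaces. The option of prescribing two directions will be used in Section \ref{sec:nonori}.

\begin{theorem}\label{thm:main}
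For every $\ell$ and every $\mu>0$ there is $n_0$ such that the following holds for all $n\ge n_0$ with $n\equiv1,3\pmod 6$. Every $\ell$-bounded decomposition $\cC$ of $K_n$ into an odd number of circuits has at least $n^{(1/6-\mu)n^2}$ orientable completions.

Moreover, suppose that directions are prescribed for at most two circuits of $\cC$. Then they extend to directions of all circuits in such a way that this many completions consist of directed triangles.
\end{theorem}

\begin{proof}
We may assume that $\mu<1/6$. Choose $\eta$ sufficiently small in terms of $\ell$, $\mu$, $t_0$, and $\eps_0$. Let $t_1$ and $\eps_1$ be supplied by Proposition \ref{prop:dec} for $d=\eta/2$. Choose $\delta$ sufficiently small in terms of all these constants, and let $n$ be large. Apply Lemma \ref{lem:random} with $t=\max\{t_0,t_1,6\}$ and $\eps=\frac12\min\{\eps_0,\eps_1,1\}$ to obtain $T$ and $R$. Then apply Lemma \ref{lem:frame} to obtain $\cP_0$.

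Let $G$ consist of the arcs of $T$ that lie neither in $R$ nor in a triangle of $\cP_0$. It omits $O(\eta^{1/2}n)$ arcs of $T$ at each vertex, so it is $(1/2,\eps_0,t_0)$-typical. Since $T$ and every packing are balanced, $G$ has the same imbalance as $R$. We may therefore apply Lemma \ref{lem:bulk}. Let $\cP_1$ be any packing satisfying its conclusions (a) and (b).

We cover the remaining arcs of $G$ one at a time. For an uncovered arc $uv$, choose a vertex $x$ such that $vx$ and $xu$ are unused arcs of $R$, and such that $x$ has been chosen fewer than $\delta^{1/2}n$ times. Add the triangle $(u,v,x)$. There are at least $\eta^2n/8$ vertices $x$ with $vx,xu\in R$. At most $\delta^{1/2}n$ vertices have been chosen too often, and at most $4\delta^{1/2}n$ arcs of $R$ are used at any vertex. So the choice is always possible.

The unused part $R'$ of $R$ is $(\eta/2,\eps_1,t_1)$-typical. It is obtained from $T$ by deleting a packing, so it is balanced and its number of arcs is divisible by $3$. By Proposition \ref{prop:dec}(a) it has a triangle decomposition. Altogether we have a triangle decomposition $\cP\supseteq\cP_0\cup\cP_1$ of $T$.

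Each triangle of $\cP\setminus(\cP_0\cup\cP_1)$ has at least two arcs in $R$, so each of its three steps has a node in $R$. A link cycle of $\cP$ with no node in $R$ is therefore a link cycle of $\cP_0\cup\cP_1$. By Lemma \ref{lem:bulk}(b), it is a link cycle of $\cP_0$. Lemma \ref{lem:frame} now gives an orientable completion that consists of directed triangles of $T$ and contains $\cP_1$.

It remains to count. Let $\cM$ be the set of completions that consist of directed triangles of $T$, and put $m=\lceil(1-\mu)n^2/6\rceil$. The packing $\cP_1$ has at least $m$ triangles, because $\eta$ and $\delta$ are small. We have shown that, with probability at least $1/2$, the random set $\cH$ contains $m$ triangles of some member of $\cM$. Each member has at most $2^{n^2/6}$ subsets, so
\[
\tfrac12\le|\cM|\,2^{n^2/6}\,n^{-(1-\delta)m}.
\]
Since $\delta\le\mu$ and $(1-\mu)^2/6\ge 1/6-\mu/3$, this gives $|\cM|\ge n^{(1/6-\mu)n^2}$ for large $n$.
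\end{proof}

A Steiner triple system has $n(n-1)/6$ triangles. Combining Theorem \ref{thm:main} with Proposition \ref{prop:nec} therefore answers the orientable question.

\begin{corollary}\label{cor:ori}
For all sufficiently large $n$, a Steiner triple system of order $n$ has an orientable biembedding if and only if $n\equiv 3$ or $7\pmod{12}$. In that case it has at least $n^{(1/6-o(1))n^2}$ orientable mates.
\end{corollary}

\section{Nonorientable biembeddings}\label{sec:nonori}

In a nonorientable surface there is no parity obstruction. We reduce to Theorem \ref{thm:main} by rearranging three triangles of the given system. Restoring them afterwards reverses a segment in each of three links, an operation familiar from Kotzig's transformations of euler circuits \cite{Kot68}.

\begin{theorem}\label{thm:nonori}
For all sufficiently large $n$, every Steiner triple system of order $n$ has a nonorientable biembedding. In fact it has at least $n^{(1/6-o(1))n^2}$ nonorientable mates.
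\end{theorem}

\begin{proof}
Let $\cS$ be the system. Choose three vertices $u_1,u_2,u_3$ that do not form a triangle of $\cS$. With subscripts modulo $3$, let $u_ix_iu_{i+1}$ be the triangle of $\cS$ containing the edge $u_iu_{i+1}$. The six vertices $u_i$ and $x_i$ are distinct. Form $\cC$ from $\cS$ by replacing these three triangles with either the two directed circuits
\[
(u_1,u_2,u_3)\quad\text{and}\quad(u_1,x_1,u_2,x_2,u_3,x_3),
\]
or the single directed circuit
\[
(u_1,u_2,u_3,u_1,x_1,u_2,x_2,u_3,x_3).
\]
Choose the alternative that makes $|\cC|$ odd. The decomposition $\cC$ is $9$-bounded. By Theorem \ref{thm:main}, these directions extend to a tournament $T$ in which $\cC$ has at least $n^{(1/6-o(1))n^2}$ completions by directed triangles. We show that each such completion $\cP$ is a nonorientable mate of $\cS$.

The transitions of $\cS$ and $\cC$ differ only at the vertices $u_i$. At $u_i$, let $e,e'$ be the arcs from $u_{i-1}$ and $x_{i-1}$. The link contains steps $e\st f$ and $e'\st f'$, where $f,f'$ are the arcs to $u_{i+1}$ and $x_i$ in some order. Since the link is a single cycle, deleting these steps leaves a path from $f$ to $e'$ and a path from $f'$ to $e$. The corresponding transitions of $\cS$ are $\{e,e'\}$ and $\{f,f'\}$, and they again join the two paths into one cycle. Hence $\cP$ is a mate of $\cS$.

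Suppose that this biembedding is orientable. Then there is a tournament $T^*$ in which all triangles of $\cS$ and $\cP$ are directed. Call an edge \emph{positive} if it has the same direction in $T$ and $T^*$, and \emph{negative} otherwise. At a vertex $v\notin\{u_1,u_2,u_3\}$, every transition pairs an entering arc with a leaving arc in both tournaments. These transitions form one cycle, so all edges at $v$ have the same sign. Any two such vertices are adjacent. After reversing $T^*$ if necessary, we may therefore assume that all edges are positive, except possibly the three edges $u_iu_{i+1}$.

The triangle $u_1u_2u_3$ is not in $\cP$, since otherwise the link at $u_2$ would contain a cycle of length $2$. So the triangle of $\cP$ containing $u_2u_3$ has a positive edge. It is directed in both tournaments, and hence $u_2u_3$ is positive as well. Then $T^*$ contains $u_2\to u_3$ and $u_2\to x_2\to u_3$. Thus the triangle $u_2x_2u_3$ of $\cS$ is not directed in $T^*$, a contradiction.
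\end{proof}

\section{The number of triangular embeddings}\label{sec:count}

There are $n^{(1/6+o(1))n^2}$ Steiner triple systems on $n$ labelled points, for $n\equiv1,3\pmod 6$; see \cite{Kee18} for a sharper estimate. So the exponents in Corollary \ref{cor:ori} and Theorem \ref{thm:nonori} cannot be improved. Since those results apply to every system, they also count triangular embeddings.

\begin{corollary}\label{cor:count}
As $n\to\infty$, the number of nonisomorphic triangular embeddings of $K_n$ is $n^{(1/3+o(1))n^2}$ in each of the following cases:
\begin{enumerate}[(a),nosep]
\item orientable embeddings, with $n\equiv 3,7\pmod{12}$;
\item nonorientable embeddings, with $n\equiv 1,3\pmod 6$.
\end{enumerate}
The same estimates hold if we count only embeddings whose faces can be properly $2$-colored.
\end{corollary}

\begin{proof}
For $n>3$, a triangular embedding is determined by its set of $n(n-1)/3$ faces, chosen from the $\binom n3$ triples of vertices. This gives the upper bound. For the lower bound, choose a Steiner triple system and then a mate of the required kind. This gives $n^{(1/3-o(1))n^2}$ ordered pairs of systems, and each isomorphism class of embeddings arises from at most $2\cdot n!$ of them.
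\end{proof}

\section{Conclusion and Future Directions}

For large orders, we have shown that the structure of a Steiner triple system has no effect on whether it can be biembedded. The only obstruction is the parity condition in the orientable case. The same is true of orientable completions of all $\ell$-bounded circuit decompositions of large complete graphs.

The most obvious remaining problem is to treat the small orders. The system of order $7$ has no nonorientable biembedding, because $K_7$ does not embed in the Klein bottle, and we know of no larger exception. Theorem \ref{thm:KS} and our probabilistic steps require very large $n$, so new constructions would be needed to reach all orders.

One can also prescribe both systems up to isomorphism. Every pair of systems of order $15$ has a nonorientable biembedding \cite{BGG04}, and it is natural to ask whether this holds for all large orders. Our method does not apply, because a relabelling of the points alters every link at once.

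Finally, we would like to know how far the bound on circuit lengths in Theorem \ref{thm:main} can be relaxed. We used it in choosing the orientation and in placing the couplers. With long circuits there may be very few orientations to choose from, and the existence of a triangle decomposition of the resulting tournament becomes part of the problem.

\appendix
\section{Appendix: Triangle decompositions of typical oriented graphs}

We derive Proposition \ref{prop:dec} from Theorem \ref{thm:KS}. We use the following case of the Blow-up Lemma \cite{KSS97}, in which superregularity is expressed by the codegree criterion of \cite{ADLRY}.

\begin{lemma}\label{lem:blow}
For every $d>0$ there is $\eps>0$ such that the following holds for large $m$ and for $j\in\{2,3\}$. Consider a $j$-partite graph with parts of size $m$. Suppose that each vertex has $(1\pm\eps)dm$ neighbors in each other part, and that any two vertices in one part have $(1\pm\eps)d^2m$ common neighbors in each other part. Then the graph contains $m$ disjoint copies of $K_j$.
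\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:dec}]
Take $t\ge 3$ at least as large as in Theorem \ref{thm:KS}, and take $\eps$ sufficiently small. Implicit constants may depend on $d$ and $t$.

(a) We first reduce to the case $3\mid n$. For a vertex $v$, the sets $N^+(v)$ and $N^-(v)$ have the same size. By typicality, Lemma \ref{lem:blow} with $j=2$ applies to the arcs from the first set to the second. The resulting perfect matching gives a packing that covers all arcs at $v$. Delete this packing and the vertex $v$. Doing this at most twice, we may assume that $3\mid n$ and that $D$ is $(d,2\eps,t)$-typical. The graph is still balanced, and its number of arcs is still divisible by $3$.

We next make the degrees equal. Put $M=\lceil(d+3\eps)n\rceil$ and $c(v)=M-d^+(v)$. Then $\eps n\le c(v)\le 6\eps n$, and the sum $C$ of the numbers $c(v)$ is divisible by $3$. Form a list containing $c(v)$ consecutive copies of each vertex $v$, and group together the positions that are congruent modulo $C/3$. This produces at most $2\eps n^2$ triples of distinct vertices, with $v$ in exactly $c(v)$ of them.

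Distribute the triples greedily among $m=\lceil\eps^{1/2}n\rceil$ classes, so that each class consists of at most $\lceil4\eps^{1/2}n\rceil$ disjoint triples. This is possible because at any time at most $m/2$ classes have reached that size, and at most $18\eps n<m/2$ classes contain a triple meeting the next one. Let $X_i$ be the union of the triples in class $i$.

For $i=1,\dots,m$ in turn, we delete vertex-disjoint triangles covering exactly the vertices outside $X_i$. To find them, note that the current graph on these vertices is $(d,O(\eps^{1/2}),t)$-typical and has order divisible by $3$. Split its vertices at random into equal parts $U_1,U_2,U_3$, and keep only the arcs from $U_1$ to $U_2$, from $U_2$ to $U_3$, and from $U_3$ to $U_1$. By Chernoff's bound, Lemma \ref{lem:blow} with $j=3$ applies for some split, and the triangles it gives are directed.

After all $m$ rounds, each vertex $v$ has indegree and outdegree $d^+(v)-(m-c(v))=M-m$. The graph is still $(d,O(\eps^{1/2}),t)$-typical, so Theorem \ref{thm:KS} decomposes it.

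(b) Apply (a) with a suitable $\eps$, and assume that $D$ is typical with half that error. Choose a list of ordered pairs in which each vertex $v$ occurs $d^+(v)-d^-(v)$ times as a first entry if this number is positive, and $d^-(v)-d^+(v)$ times as a second entry if that number is positive, and does not occur otherwise. There are at most $n^{5/3}$ pairs.

For each pair $(u,v)$ in turn, delete a directed path $u\to x\to v$ whose middle vertex has so far been a middle vertex fewer than $4d^{-2}n^{2/3}$ times. There are originally $(1\pm\eps)d^2n$ paths of length two from $u$ to $v$. At most $d^2n/4$ middle vertices have been used too often, and $O(n^{2/3})$ of the paths have lost an arc. So a suitable path exists, and at the end the graph is balanced.

Now delete at most two arc-disjoint directed $4$-cycles, which exist by typicality, to make the number of arcs divisible by $3$. We have deleted $O(n^{2/3})$ arcs at each vertex, and by (a) the rest of $D$ has a triangle decomposition.
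\end{proof}

\end{document}
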